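# Hilbert's tenth problem for the Grigorchuk group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the first Grigorchuk group. We prove that no algorithm decides whether a finite system of equations over $G$ has a solution. More precisely, a subset of $G^r$ is Diophantine if and only if it is recursively enumerable. It follows that the Diophantine problem is undecidable in $(\mathbb Z/2)\wr G$ and in every infinite finitely generated subgroup of $G$. It also follows that one first-order sentence characterises $G$ among finitely generated groups, and that a fixed product of three finitely generated subgroups of $G$ has undecidable membership problem.

## 1. Introduction

The *Diophantine problem* for a finitely generated group $H$ asks for an algorithm deciding whether a finite system of equations with coefficients in $H$ has a solution in $H$. A subset of $H^r$ is *Diophantine* if it is a coordinate projection of the solution set of such a system. Inequations are not allowed. A subset of $H^r$ is *recursively enumerable* (r.e.) if the set of tuples of words representing its elements is r.e.

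### Previous results

Throughout, $G$ is the first Grigorchuk group [Gr80]. Its word problem is decidable, and Leonov [Le] and Rozhkov [Ro] solved its conjugacy problem. The strongest algorithmic result on equations in $G$ is due to Lysenok, Miasnikov and Ushakov [LMU]: solvability of quadratic equations is decidable. They also showed that $G$ has finite commutator width, and Bartholdi, Groth and Lysenok [BGL] showed that the width is 2.

The general problem remained open. In October 2026, Catli and Myasnikov [CM, §1] named $G$, $(\mathbb Z/2)\wr G$ and the lamplighter group as the most interesting unresolved cases among groups related to wreath products.

Grigorchuk and Wilson [GW] proved that $G$ is subgroup separable and that membership in its finitely generated subgroups is decidable. D'Angeli and Rodaro [DR] recently found two such subgroups whose product is not separable. Membership in their product is still decidable.

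### New results

Our main result is the analogue for $G$ of the Davis–Putnam–Robinson–Matiyasevich theorem.

**Theorem A.** *A subset of $G^r$ is Diophantine if and only if it is recursively enumerable.*

**Corollary B.** *The Diophantine problem for $G$ is undecidable. In fact there is one finite system $\Sigma(z,x_1,\dots,x_e)$ such that it is undecidable, given $g\in G$, whether $\Sigma(g,x_1,\dots,x_e)$ has a solution.*

**Corollary C.** *The Diophantine problem is undecidable in every finitely generated group that retracts onto $G$, such as $(\mathbb Z/2)\wr G$. It is also undecidable in every group abstractly commensurable with $G$, and hence in every infinite finitely generated subgroup of $G$.*

**Corollary D.** *The group $G$ is bi-interpretable, with parameters, with arithmetic. There is a first-order sentence whose only finitely generated model, up to isomorphism, is $G$.*

**Corollary E.** *There are three finitely generated subgroups of $G$ whose product has undecidable membership problem. In particular, rational subset membership in $G$ is undecidable.*

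This settles two of the three cases named in [CM]. We do not address the decidability of a single equation.

### Method

The starting point is the analysis of subdirect products by Grigorchuk, Leemann and Nagnibeda [GLN, §3]. They isolate one coordinate by taking the commutator of elements $(g,x,1,\dots)$ and $(h,1,y,\dots)$. Coordinates that cannot be separated in this way are tied together in diagonal subgroups.

We apply the commutator argument to unboundedly many coordinates at once, namely the subtrees hanging off the ray $111\cdots$. This gives fixed words whose values are supported in one arbitrarily deep subtree (§4). An explicit failure of the local–global principle (§5) forces the depth to be finite. We can then define diagonal elements on a variable level of the tree by equations (§6). These let us impose a Diophantine condition at every vertex of that level simultaneously (§7), which is enough to simulate computation (§8).

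## 2. Preliminaries

Let $T=\{0,1\}^*$ be the rooted binary tree, with levels $T_n=\{0,1\}^n$. Automorphisms act on the left, and sections are defined by $g(vw)=g(v)\,g|_v(w)$. We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. If $g$ fixes $T_1$, we write $g=(g|_0,g|_1)$.

The automorphism $v*g$ acts as $g$ on the subtree at $v$ and trivially elsewhere. We say it is *supported below $v$*. Put
$$\Delta_n(g)=\prod_{v\in T_n}v*g .$$
An automorphism $x$ is *trivial below $v$* if $x(v)=v$ and $x|_v=1$. If $f$ fixes $T_n$ pointwise and $v\in T_n$, then
$$(f^g)|_v=(f|_{g(v)})^{\,g|_v},\qquad g\,(v*k)\,g^{-1}=g(v)*\bigl(g|_v\,k\,(g|_v)^{-1}\bigr).\tag{1}$$

The group $G$ is generated by the automorphism $a$ that changes the first letter, and by
$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b).$$
These are involutions, and $V=\{1,b,c,d\}$ is a Klein four-group. Let $\mathrm{St}(n)$ be the pointwise stabiliser of $T_n$ in $G$. Put $t=(ab)^2=(ca,ac)$, and let $K$ be the normal closure of $t$.

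We use the following facts. The first five are standard; see [dlH, Chapter VIII], [Gr00] and [BGS]. The last is [BGL, Theorem A].

* **(F1)** $G$ is a 2-group with decidable word problem. The elements $ad$, $ac$, $ab$ have orders $4$, $8$, $16$.
* **(F2)** $G$ is transitive on each level and contains the sections of its elements. For each vertex $v$, every element of $G$ is the section at $v$ of an element of $G$ fixing $v$.
* **(F3)** For each $g\in G$, all sections of $g$ on sufficiently deep levels lie in $\mathcal N=\{1,a,b,c,d\}$.
* **(F4)** $G/K=\langle b\rangle\times\langle a,d\rangle$ is the product of a group of order 2 and a dihedral group of order 8. The group $K$ is generated by $S_0=\{t,(t,1),(1,t)\}$ and contains $v*K$ for every $v$. If $|v|\ge2$, the elements of $G$ supported below $v$ are exactly those of $v*K$.
* **(F5)** Every nontrivial normal subgroup of $G$ contains some $\mathrm{St}(n)$.
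* **(F6)** Every element of $[K,K]$ is a product of two commutators of elements of $K$.

The subgroups $K_n=\prod_{v\in T_n}v*K$ form a decreasing sequence of normal subgroups of finite index, and $K_n\le K\cap\mathrm{St}(n)$.

The definition of $b,c,d$ gives one more fact.

* **(F7)** Let $n\geq1$. The elements $b,c,d$ fix $1^n$ and $1^{n-1}0$. Their sections at $1^n$ are $b,c,d$, cyclically shifted $n$ times. Their sections at $1^{n-1}0$ are $a,a,1$ in some order. All their other sections on $T_n$ are trivial.

**Lemma 1.** (i) *A subgroup of finite index in $G$ has trivial centraliser in $G$.*

(ii) *Suppose $U\subseteq G$ has trivial centraliser in $G$. Then $x\in G$ commutes with every element of $v*U$ if and only if $x$ is trivial below $v$.*

*Proof.* (i) A nontrivial $x$ moves some vertex $v$. By (F5), we can take $v$ so deep that $v*t$ lies in the subgroup. By (1), $x$ does not commute with $v*t$.

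(ii) Since $U$ contains a nontrivial element, (1) shows that $x$ centralises $v*U$ exactly when $x(v)=v$ and $x|_v$ centralises $U$. ∎

## 3. Finite unions

Call a subset of $K^r$ *$K$-Diophantine* if it is a projection of the solution set of a finite system with coefficients in $G$ and all unknowns ranging over $K$. Both Diophantine and $K$-Diophantine conditions are closed under conjunction and existential quantification.

**Lemma 2.** *Both classes are closed under finite unions. The subgroup $K$ is Diophantine, and a subset of $K^r$ is Diophantine if and only if it is $K$-Diophantine.*

*Proof.* The disjunction of two systems $\bigwedge_iA_i=1$ and $\bigwedge_jB_j=1$ is equivalent to $\bigwedge_{i,j}(A_i=1\text{ or }B_j=1)$. So it suffices to express "$x=1$ or $x'=1$", for $x,x'\in G$, by a system whose auxiliary unknowns may range over either $G$ or $K$.

Let $v\in T_2$. By Lemma 1 and (F4), the subgroup $v*K$ is defined by commutation with the elements $v'*k$, where $v'\in T_2\setminus\{v\}$ and $k\in S_0$.

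By Lemma 1, $x=1$ if and only if $[x,k]=1$ for all $k$ in a finite generating set of $K_2$. Each $[x,k]$ lies in $K_2$, so equations specify its four components in the subgroups $v*K$. Conjugating these components by constants, we obtain finitely many elements $z_i\in00*K$, determined from $x$ by equations. They are all trivial exactly when $x=1$. In the same way we obtain elements $z'_j\in01*K$ from $x'$.

Now "$z_i=1$ or $z'_j=1$" holds if and only if $(z_iz'_j)^h\in00*K$ for some $h$. Indeed, conjugation preserves the number of nontrivial components of an element of $K_2$. Conversely, if one factor is trivial, then $h=1$ or $h=t$ works. This proves the first assertion.

The subgroup $K_2$ is Diophantine, and $K$ is a finite union of its cosets. Hence $K$ and all $K$-Diophantine sets are Diophantine. Conversely, take a system defining a subset of $K^r$. Replace each auxiliary unknown by $gz$, where $z$ ranges over $K$ and $g$ is a coset representative of $K$. Then take the union over the finitely many choices of representatives. ∎

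From now on we use finite disjunctions freely.

## 4. Words supported in one subtree

For a group $H$ containing $V$, let $R(H)$ be the subgroup generated by all elements
$$\bigl[[s_1^{h_1},s_2^{h_2}],s_3^{h_3}\bigr],\qquad \{s_1,s_2,s_3\}=\{b,c,d\},\quad h_i\in H.\tag{2}$$
It is normal in $H$. Put $L=R(G)$.

We have $L\ne1$. Otherwise each $[b,c^h]$ would centralise the normal closure of $d$, and so would be trivial by (F5) and Lemma 1. Then $b$ would centralise the normal closure of $c$, which is impossible for the same reason.

By (F5), we may therefore fix for the rest of the paper an integer $m\ge1$ with
$$K_m\le L\cap[K,K].$$

Let $F$ be the free product of $V$ and an infinite cyclic group $\langle Y\rangle$. We regard $w\in F$ as a word in the unknown $Y$, with value $w(y)$ at $y\in G$. Evaluation at $a$ maps $F$ onto $G$, and so maps $R(F)$ onto $L$.

Let $L^2$ be the subgroup generated by the squares of $L$. Since $L$ is finitely generated, $G/L^2$ is a finite 2-group. Let $W\subset R(F)$ be the finite set of elements (2) in which each $h_i$ is a word of length at most $|G/L^2|$ in $b,c,d,Y^{\pm1}$. Write $W(y)=\{w(y):w\in W\}$.

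For $y\in G$, put
$$N(y)=\sup\{n: y(1^n)=1^n\}\in\mathbb N\cup\{\infty\}.$$

**Lemma 3.** *Let $y\in G$.*

(i) *If $y$ fixes $1^n$ and $w\in R(F)$, then $w(y)$ is supported below $1^n$. In particular, $w(y)=1$ if $N(y)=\infty$.*

(ii) *If $N=N(y)<\infty$, then $W(y)=1^N*U$ for a set $U$ with trivial centraliser. Hence $x\in G$ centralises $W(y)$ if and only if $x$ is trivial below $1^N$.*

*Proof.* (i) For $j<n$, the group $\langle y,V\rangle$ fixes $1^j0$, so taking the section there is a homomorphism. By (F7) it kills one of $b,c,d$. It therefore kills every element (2) of $\langle y,V\rangle$.

(ii) Let $y'=y|_{1^N}$. The set $W$ is invariant under permutations of $b,c,d$, so (i) and (F7) give $U=W(y')\subseteq L$.

Since $y'\notin\mathrm{St}(1)$, the elements $y',b,c,d$ generate $G$ modulo squares. By the Burnside basis theorem they generate the finite 2-group $G/L^2$. Each element of that group is then represented by a word of length at most $|G/L^2|$ in them. Consequently $\langle U\rangle L^2=L$.

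By the Burnside basis theorem again, $\langle U\rangle$ and $L$ have the same image in each finite 2-group $G/\mathrm{St}(n)$. An element centralising $U$ thus centralises $L$ modulo every $\mathrm{St}(n)$, and hence centralises $L$. Now apply Lemma 1. ∎

In particular, the subgroup $P=\{x\in G:N(x)=\infty\}$ is defined by the finitely many equations $w(x)=1$, $w\in W$.

## 5. A system with approximate solutions but no solution

We need equations that force $N(y)$ to be finite. They come from the next lemma. Put
$$E(x,s)=\bigl[\,x^2\,(x^2)^{[x,s]},\ s\,\bigr],\qquad \theta=bada=(ab,c),\qquad \gamma=dac.$$
Define $x_0=\theta$ and $x_{n+1}=(\gamma,x_n)$.

**Lemma 4.** (i) *For all $n$ we have $x_n\in P\cap\theta K$, and $E(x_n,s)\in1^n*K$ for $s=b,c,d$.*

(ii) *No $x\in P\cap\theta K$ satisfies $E(x,b)=E(x,c)=E(x,d)=1$.*

*Proof.* We will use the identities $aba=(c,a)$, $ada=(b,1)$ and $(ca)^2=(ad,da)$.

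*Step 1: $E(\gamma,a)=1$.* We have $\gamma=a\cdot(ba,d)$. Hence $\gamma^2=(ca,bad)$ and $[\gamma,a]=(ac,ca)$. It follows that $(\gamma^2)^{[\gamma,a]}=(ca,adaba)$. Moreover,
$$bad\cdot adaba=b\cdot ada\cdot d\cdot aba=(a,c)(b,1)(1,b)(c,a)=(ad,da)=(ca)^2 .$$
So $\gamma^2(\gamma^2)^{[\gamma,a]}=((ca)^2,(ca)^2)$, which commutes with $a$.

*Step 2: $E(h,a)\ne1$ for every $h\in abK$.* By (F4), $K/K_1$ is generated by $t$. It has order 4, because $ac$ has order 4 modulo $K$. Both $a$ and $b$ invert $t$, while $t^d=(ca,(ac)^b)\equiv t\pmod{K_1}$. Thus $a$, $b$ and $c$ all act on $K/K_1$ by inversion.

Consequently $t=(ca,ac)$ centralises $K_1/K_2\cong(K/K_1)^2$, and $b=(a,c)$ inverts it. So $M=K/K_2$ is abelian. Write it additively, with generators $t$, $e_0=(t,1)$ and $e_1=(1,t)$. Then:

* $b$ acts on $M$ as $-1$;
* $a$ negates $t$ and exchanges $e_0$ and $e_1$;
* $8t=4e_0=4e_1=0$;
* $4t\ne0$, because $(ca)^4=((ad)^2,(da)^2)\notin K_1$.

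Let $h=abk$ with $k\in K$. Both $h^2$ and $[h,a]$ lie in $K$. The image of $h^2=t\,k^{ab}k$ in $M$ is $\mu=t+k-k^a$, which is negated by $a$. The image of $h^2(h^2)^{[h,a]}$ is $2\mu$, so that of $E(h,a)$ is $-4\mu$. Since $k-k^a\in\langle2t,\,e_0-e_1\rangle$, we get $-4\mu=-4t\neq0$.

*Step 3: the coset $\theta K$.* Since $K=\langle t\rangle K_1$, this coset consists of the pairs $(h,x')$ such that
$$h\in ab(ca)^jK,\qquad x'\in c(ac)^jK\qquad\text{for some }j\in\{0,1,2,3\}.\tag{3}$$
Modulo $K$ we have $ab(ca)^2\equiv b\cdot dad\equiv\gamma$ and $c(ac)^2\equiv b\cdot ada=\theta$. So for $j=2$ the conditions read $h\in\gamma K$ and $x'\in\theta K$.

*Proof of (i).* Step 3 and induction give $x_n\in\theta K$. Since $\theta\in P$, also $x_n\in P$. For $j<n$, the section of $E(x_n,s)$ at $1^j0$ is $E(\gamma,a)$ or $E(\gamma,1)$, and both are trivial. Its section at $1^n$ is $E(\theta,s|_{1^n})$, which lies in $K$ because $\theta^2\in K$.

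*Proof of (ii).* Suppose $x=(h,x')$ is a solution. Taking sections gives $E(h,a)=1$ and $E(x',s)=1$ for $s=b,c,d$. Also $x'\in P\le\mathrm{St}(1)$, so $j$ is even in (3). Step 2 excludes $j=0$. Hence $x'\in\theta K$, and $x'$ is again a solution.

By induction, $x|_{1^n}\in\theta K$ for all $n$. But $\theta K$ is disjoint from $\mathcal N$ by (F4). This contradicts (F3). ∎

## 6. Markers and diagonal elements

For $w\in R(F)$, let $D_w(y,z)$ be the following finite system:
$$z\,w(y)^{-1}\text{ centralises }W(y),\qquad [z,a]=1,\qquad [z,s]=[w(y),s]\quad(s=b,c,d).$$

**Lemma 5.** *Suppose $1\le N=N(y)<\infty$, and write $w(y)=1^N*u$. An element $z\in G$ satisfies $D_w(y,z)$ if and only if $[u,a]=1$ and $z=\Delta_N(u)$.*

*Proof.* By Lemma 3, the first condition says that $z$ fixes $1^N$ and has section $u$ there.

Suppose all the conditions hold. For each generator $s\in\{a,b,c,d\}$, the commutator $[z,s]$ is supported below $1^N$. So the permutation of $T_N$ induced by $z$ commutes with a transitive group and has a fixed point. Hence $z\in\mathrm{St}(N)$. By (1),
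$$z|_v=(z|_{s(v)})^{\,s|_v}\qquad\text{for all }v\in T_N\setminus\{1^N\}.$$
If $s(v)\ne v$, then $s|_v=1$ by (F7). At least one of the two vertices $v,s(v)$ differs from $1^N$, so $z|_v=z|_{s(v)}$. Transitivity now gives $z=\Delta_N(u)$. Taking $v=1^{N-1}0$ and $s$ with $s|_v=a$ gives $[u,a]=1$.

The converse follows directly from (1) and (F7). ∎

Call $y\in G$ a *marker* if $N(y)$ is a finite positive multiple of 3 and $y|_{1^{N(y)}}=a$. By (F2), every positive multiple of 3 occurs. For a marker $y$, Lemma 3 and (F7) give
$$w(y)=1^{N(y)}*w(a)\qquad\text{for all }w\in R(F).\tag{4}$$

**Proposition 6.** *The set of markers is Diophantine.*

*Proof.* By Lemma 4(i), $E(x_m,s)\in K_m\le L$. Choose $w_s\in R(F)$ with $w_s(a)=E(x_m,s)$, for $s=b,c,d$. Put
$$W'=\{w(b^Y),\,w(c^Y):w\in W\}\subset R(F).$$
Consider the following conditions on $y$. Each is Diophantine, by Lemma 2 and the remark after Lemma 3.

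1. $y\in\mathrm{St}(1)$.
2. There is $x\in P\cap\theta K$ with $E(x,s)=w_s(y)$ for $s=b,c,d$.
3. For each $\rho\in W'$ and $\varepsilon=\pm1$, the system $D_w(y,z)$ with $w=\rho\,\rho^{Y^\varepsilon}$ has a solution $z$.
4. $(yd)^4$ centralises $W(y)$.

Let $y$ be a marker, with $N=N(y)$. Condition 1 is clear, and condition 4 follows from $(ad)^4=1$. Condition 2 holds with $x=x_{N+m}$, by Lemma 4(i) and (4).

For condition 3, note that $b^y$ and $c^y$ fix $1^{N+1}$. So $\rho(y)=1^{N+1}*u$, and $u\in K$ by (F4). Then $w(y)=1^N*(u,u)$, and $z=\Delta_{N+1}(u)\in G$ is a solution by Lemma 5.

Conversely, suppose $y$ satisfies the four conditions. If $N(y)=\infty$, then each $w_s(y)$ is trivial, and condition 2 contradicts Lemma 4(ii). So $1\le N=N(y)<\infty$. Let $y'=y|_{1^N}$. It exchanges the two vertices of $T_1$.

For $s\in\{b,c\}$, the element $s^y$ fixes $1^{N+1}$, and its section there is conjugate to $s|_{1^N0}$. By (F7), $s|_{1^N0}=a$ for at least one such $s$, and then $N(s^y)=N+1$. By Lemma 3,
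$$\rho(y)=1^{N+1}*u_\rho\qquad(\rho\in W'),$$
where the set $\{u_\rho:\rho\in W'\}$ has trivial centraliser.

Put $h_\varepsilon=(y'^{\,\varepsilon})|_0$. By (1), the section of $\rho(y)\rho(y)^{y^\varepsilon}$ at $1^N$ is $(u_\rho^{h_\varepsilon},u_\rho)$. By condition 3 and Lemma 5, this commutes with $a$. So $h_\varepsilon$ centralises every $u_\rho$, and $h_1=h_{-1}=1$. Since $h_1=y'|_0$ and $h_{-1}=(y'|_1)^{-1}$, we get $y'=a$.

Finally, condition 4 gives $(a\cdot d|_{1^N})^4=1$. By (F1), this forces $d|_{1^N}=d$. So 3 divides $N$. ∎

Call a function of a marker $y$ *available* if its graph is Diophantine.

**Corollary 7.** *For fixed $l\in L$ and $k\in K$, the functions $y\mapsto1^{N(y)}*l$ and $y\mapsto\Delta_{N(y)+m}(k)$ are available.*

*Proof.* The first is given by a word, by (4). For the second, note that $\Delta_m(k)$ lies in $L$ and commutes with $a$. Choose $w\in R(F)$ with $w(a)=\Delta_m(k)$ and apply Lemma 5. ∎

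## 7. Labellings of a level

For a marker $y$, write
$$n=n(y)=N(y)+2m+2,\qquad p=1^n,\qquad q=1^{n-1}0 .$$
A *labelling* is an element $f\in K_n$. We view it as an arbitrary function $T_n\to K$, with values $f[v]=f|_v$. The same notation applies to tuples of labellings.

For fixed $k\in K$, the labellings $p*k$, $q*k$ and $\Delta_n(k)=\Delta_{N(y)+m}(\Delta_{m+2}(k))$ are available by Corollary 7.

**Proposition 8.** *Let $A\subseteq K^r$ be Diophantine. The following condition on $(y,f)\in G\times G^r$ is Diophantine: $y$ is a marker, $f$ is a tuple of labellings, and $f[v]\in A$ for all $v\in T_{n(y)}$.*

*Proof.* Put $n_0=N(y)+m$, so that $n=n_0+m+2$. The elements $\Delta_{n_0}(k)$ are available.

*Step 1: a Diophantine set between $K_n$ and $K_{n_0}$.* We combine the classical double commutator trick with finite commutator width; compare [Fi]. Let $\Pi$ be the set of products of eight elements of the form
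$$[[\Delta_{n_0}(t),z],z'],\qquad z,z'\in G.$$
By normality, $\Pi\subseteq K_{n_0}$.

Fix $u\in T_2$ and take $z,z'\in\prod_{v\in T_{n_0}}vu*K$. Since $t$ moves $u$, the conjugate of $z$ by $\Delta_{n_0}(t)$ commutes with both $z$ and $z'$. So the displayed element equals $[z,z']$.

The sections of an element of $K_n$ on level $n_0+2$ lie in $K_m\le[K,K]$. By (F6), two factors for each of the four vertices $u$ suffice to express it. Hence $K_n\subseteq\Pi$.

*Step 2: defining $K_n$.* For $u\in T_{m+2}$, put $Q_u=\prod_{v\in T_{n_0}}vu*K$. By Lemma 1 and (F4), $Q_u$ is the set of elements of $\Pi$ that commute with
$$\Delta_{n_0}(u'*k)\qquad\text{for all }u'\in T_{m+2}\setminus\{u\},\ k\in S_0 .$$
The group $K_n$ is the direct product of the $Q_u$, whose number does not depend on $y$. So membership in $K_n$, and the decomposition into these components, are Diophantine uniformly in $y$.

*Step 3: conjugating all labels by a fixed $g\in G$.* We first show that for $|u|\ge3$ there is $h_u\in K$ that fixes $u$ and has $h_u|_u=g$.

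Let $J_i$ be the group of sections at $1^i$ of the elements of $K$ fixing $1^i$. These groups increase with $i$, since $1*K\le K$. From $t=(ca,ac)$ we get $ac\in J_1$. From $(ac)^2=(da,ad)$ we get $ad\in J_2$, and so $b=(ad)^{-1}ac\in J_2$. Hence $c\in J_3$, and $J_3=G$. The claim follows for $u=1^i$, and then for all $u$ by transitivity and normality of $K$.

For $u\in T_{m+2}$, conjugation by $\Delta_{n_0}(h_u)$ conjugates every label of an element of $Q_u$ by $g$. By Step 2, the relation "$f'[v]=f[v]^g$ for all $v$" between labellings is therefore Diophantine, uniformly in $y$.

*Step 4.* We may assume $A\neq\emptyset$. By Lemma 2, $A$ is defined by a system with unknowns in $K$. Collecting coefficients, we write each equation as
$$\prod_i(z_{j_i}^{\pm1})^{g_i}=k,\qquad g_i\in G.\tag{5}$$
Here $k\in K$, because the system has a solution.

Replace each unknown by an unknown labelling, each conjugation by the operation of Step 3, and $k$ by $\Delta_n(k)$. The resulting condition says that the original system holds at every vertex of $T_n$. Witnesses can be chosen independently at different vertices, so this proves the proposition. ∎

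**Corollary 9.** *Let $B\subseteq G\times K^r\times K^r$ be Diophantine. The following condition on $(y,g,f)$ is Diophantine: $y$ is a marker, $g\in G$, $f$ is a tuple of labellings, and*
$$\bigl(g|_v,\ f[v],\ f[g(v)]\bigr)\in B\qquad\text{for all }v\in T_n .$$

*Proof.* The set
$$A=\bigl\{\bigl((k^h)_{k\in S_0},\,x,\,x'^{\,h}\bigr):(h,x,x')\in B\bigr\}\subseteq K^{3+2r}$$
is Diophantine. Apply Proposition 8 to the labellings $\bigl((\Delta_n(k)^g)_{k\in S_0},f,f^g\bigr)$. By (1), their value at $v$ is
$$\bigl((k^{g|_v})_{k\in S_0},\ f[v],\ f[g(v)]^{\,g|_v}\bigr).$$
By Lemma 1, the first three entries determine $g|_v$. So this value lies in $A$ exactly when the required condition holds at $v$. ∎

We call such conditions *local rules*. The element $g$ may be an unknown or a constant.

A local rule may distinguish the cases $v=p$, $v=q$ and $v\notin\{p,q\}$. To do so, include $p*t$ and $q*t$ among the labellings and test whether their values are $t$ or $1$. Being a constant labelling is also expressed by local rules, namely $f[s(v)]=f[v]$ for $s=a,b,c,d$.

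The next lemma labels each vertex by its own address.

**Lemma 10.** *For fixed $k\in K$, the labelling $\alpha_k$ defined by $\alpha_k[v]=v*k$ is available.*

*Proof.* By Corollary 7, the set
$$\mathcal M=\bigl\{(1^j*k,\ 1^j*t,\ 1^{j-1}0*t):j=n(y')\text{ for some marker }y'\bigr\}$$
is Diophantine. Impose the following conditions on two labellings $f,f'$. They are Diophantine by Corollary 9.

* There is a constant triple of labellings $(\phi_1,\phi_2,\phi_3)$ with value in $\mathcal M$ such that $f[p]=\phi_1[p]$, $f'[p]=\phi_2[p]$ and $f'[q]=\phi_3[q]$.
* We have $f[s(v)]=s\,f[v]\,s^{-1}$ and $f'[s(v)]=s\,f'[v]\,s^{-1}$ whenever $s=a$, or $s\in\{b,c,d\}$ and $v\notin\{p,q\}$.

In all cases of the second rule, $s|_v=1$ by (F7). So $(\alpha_k,\alpha_t)$ is a solution, with $j=n$.

Conversely, take any solution, and let $j$ correspond to the value of $(\phi_1,\phi_2,\phi_3)$. The pairs $(s,v)$ omitted from the second rule satisfy $s(v)=v$. So each $v\in T_n$ is reached from $p$ by steps to which the rule applies. The product $g$ of these steps satisfies
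$$g(p)=v,\qquad g|_p=1,\qquad f[v]=g(1^j*k)g^{-1},\qquad f'[v]=g(1^j*t)g^{-1}.$$

Take $v=q$. Then $g(1^n)=1^{n-1}0$, so $N(g)=n-1$. Since $f'[q]=1^{j-1}0*t$, formula (1) also gives $g(1^j)=1^{j-1}0$, so $N(g)=j-1$. Hence $j=n$.

For arbitrary $v$, formula (1) now gives $f[v]=v*k$. ∎

Addresses let us compare an element of $K$ with a label.

**Lemma 11.** *There is a Diophantine set $\mathcal T$ of triples $(y,g,f)$, with $y$ a marker and $g\in K$, such that:*

(i) *if $(y,g,f)\in\mathcal T$, then $f=\Delta_{n(y)}(g)$;*

(ii) *for each $g\in K$, we have $(y,g,\Delta_{n(y)}(g))\in\mathcal T$ for all markers $y$ with $n(y)$ large enough.*

*Proof.* Require $f$ to be a constant labelling, and impose the following local rule at every $v\in T_n$. For some $\nu\in\mathcal N$,
$$g|_v=\nu\qquad\text{and}\qquad f[v]\,\alpha_k[v]\,f[v]^{-1}=\alpha_{\nu k\nu^{-1}}[g(v)]\quad\text{for all }k\in S_0 .$$
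Only finitely many address labellings occur, so this defines a Diophantine set $\mathcal T$.

Let $x$ be the constant value of $f$. By (1), the last equations read
$$x(v)*\bigl(x|_v\,k\,(x|_v)^{-1}\bigr)=g(v)*(\nu k\nu^{-1})\qquad(k\in S_0).$$
By Lemma 1, they are equivalent to $x(v)=g(v)$ and $x|_v=\nu$.

So the rule holds at all vertices exactly when $x=g$ and all sections of $g$ on $T_n$ lie in $\mathcal N$. This gives (i), and (ii) follows from (F3). ∎

## 8. Proof of Theorem A

**Proposition 12.** *The equivalence relation on $K^r$ generated by a Diophantine relation $B\subseteq K^r\times K^r$ is Diophantine.*

*Proof.* By Lemma 2, we may assume $B$ is reflexive and symmetric. Consider the following Diophantine condition on $x,x'\in K^r$. There are a marker $y$ and $r$-tuples of labellings $\phi,\phi',f$ such that:

* $(y,x_i,\phi_i)\in\mathcal T$ and $(y,x'_i,\phi'_i)\in\mathcal T$ for $1\le i\le r$;
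* $f[p]=\phi[p]$ and $f[q]=\phi'[q]$;
* $(f[v],f[s(v)])\in B$ for all $v\in T_n$ and $s\in\{a,b,c,d\}$.

If this holds, then $f[p]=x$ and $f[q]=x'$ by Lemma 11(i). The Schreier graph of $G$ on $T_n$ is connected, so $x$ and $x'$ are equivalent.

Conversely, let $x=z_0,z_1,\dots,z_e=x'$ be a $B$-chain. The distance from $p$ to $q$ in the Schreier graph tends to infinity with $n$. Indeed, $g(p)=q$ implies $N(g)=n-1$, and a ball in $G$ has only finitely many elements.

Choose a marker with $n$ so large that $\operatorname{dist}(p,q)\ge e$ and Lemma 11(ii) applies to all entries of $x$ and $x'$. Then
$$f[v]=z_{\min(e,\ \operatorname{dist}(p,v))}$$
satisfies the conditions. ∎

Apply Proposition 12 to right multiplication by the generators of a finitely generated subgroup of $K^r$. The subgroup is the equivalence class of the identity, so it is Diophantine. In particular, for each fixed vertex $u$, the diagonal subgroup $\{(x,u*x):x\in K\}$ is Diophantine.

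*Proof of Theorem A.* Diophantine sets are r.e. because the word problem is decidable. For the converse, split an r.e. set according to the cosets of $K^r$ and translate the pieces. By Lemma 2, it suffices to treat an r.e. set $Z\subseteq K^r$.

*Coding words.* Encode a binary word $w$ by $\widehat w=w*t\in K$. Since $t$ moves every vertex of $T_2$, the word $w$ is the longest common prefix of the vertices moved by $\widehat w$. So the coding is injective. Moreover, $\widehat w=u*x$ holds if and only if $w=uw'$ and $x=\widehat{w'}$ for some word $w'$.

It follows that the set $\mathcal C$ of all codes is the class of $t$ under the equivalence relation generated by $x\sim0*x$ and $x\sim1*x$. By Proposition 12, $\mathcal C$ is Diophantine.

*Evaluating words.* Choose $\ell\geq1$ and a family $(z_u)_{u\in T_\ell}$, possibly with repetitions, that generates $K^r$ as a monoid. For $w=u_1\cdots u_e$ with all $u_i\in T_\ell$, put $\operatorname{ev}(w)=z_{u_1}\cdots z_{u_e}$. The set
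$$\mathcal E=\{(\widehat w,\operatorname{ev}(w)):\ell\text{ divides }|w|\}$$
is the class of $(t,1)$ under the equivalence relation generated by $(x,z)\sim(u*x,z_uz)$, $u\in T_\ell$. Indeed, each element of $\mathcal E$ is reached from $(t,1)$, and $\mathcal E$ is closed under these steps in both directions by the property of the coding above. So $\mathcal E$ is Diophantine.

*Running a machine.* The language
$$\Lambda=\{w:\ell\text{ divides }|w|,\ \operatorname{ev}(w)\in Z\}$$
is r.e. Since two stacks simulate a Turing tape, $\Lambda$ is accepted by a deterministic machine with finite control and two binary stacks. The machine starts with its input on the first stack and the second stack empty. We may assume that it accepts by reaching one final configuration, from which there is no move.

Assign distinct elements of $K$ to the states. Encode a configuration as $(\text{state},\widehat w,\widehat{w'})\in K^3$, with the top of each stack on the left. For $x,x'\in\mathcal C$:

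* the stack $x$ is empty when $x=t$;
* pushing the letter $i$ is the relation $x'=i*x$;
* reading and popping the letter $i$ is the relation $x=i*x'$.

The one-step relation on encoded configurations is therefore Diophantine. By Proposition 12, so is the equivalence relation it generates.

The machine is deterministic, so a configuration leads to acceptance if and only if its successor does. The class of the final configuration thus consists exactly of the configurations leading to acceptance. (This observation goes back to Post [Po].) Hence $\widehat\Lambda=\{\widehat w:w\in\Lambda\}$ is Diophantine, and so is
$$Z=\{z:\text{there is }x\in\widehat\Lambda\text{ with }(x,z)\in\mathcal E\}.\qquad∎$$

## 9. Proofs of the corollaries

Fix an r.e. undecidable set $I\subseteq\mathbb N$, and put $Z_I=\{1^e*t:e\in I\}\subseteq K$. The map $x\mapsto1*x$ is an endomorphism of the finitely generated group $K$, so a word for $1^e*t$ can be computed from $e$. These elements are distinct. Hence $Z_I$ is r.e. and has undecidable membership problem.

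**Proof of Corollary B.** Apply Theorem A to $Z_I$. ∎

**Proof of Corollary C.** If $H$ retracts onto $G$, a system with coefficients in $G$ is solvable in $H$ exactly when it is solvable in $G$. This is the retract principle of [CM].

Now let $H$ be commensurable with $G$. Identify a normal subgroup $H_0$ of finite index in $H$ with a subgroup of finite index in $G$. Choose $i$ with $K_i\le H_0$, and fix $v\in T_i$ and $u\in T_{m+2}$. We repeat the proof of Proposition 8 with constants from $H_0$.

The products of eight elements $[[v*t,z],z']$, with $z,z'\in H$, lie in $H_0$ and include all of $v*K_{m+2}$. Among these products, those commuting with $u'*k$ for all $u'\in T_{i+m+2}\setminus\{vu\}$ and $k\in S_0$ form exactly $vu*K$. So $vu*K$ is Diophantine in $H$. Conjugation of this copy of $K$ by any fixed $g\in G$ is induced by the constant $v*h_u\in H_0$, with $h_u$ as in Step 3.

Equations of the form (5) therefore translate into equations over $H$. So $vu*Z_I$ is Diophantine in $H$, and the Diophantine problem for $H$ is undecidable.

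Finally, every infinite finitely generated subgroup of $G$ is commensurable with $G$, by [GW]. ∎

**Proof of Corollary D.** Since the word problem is decidable, there is a computable bijection $\mathbb N\to G$. Use it to transport addition and multiplication to operations $\oplus,\otimes$ on $G$. Their graphs are r.e., so by Theorem A they are definable in the group, with parameters. Conversely, the group law is computable, so it is definable in $(G,\oplus,\otimes)\cong(\mathbb N,+,\times)$. This proves bi-interpretability.

The second assertion follows from Khélif's theorem [Kh]; see also [Ni]. It states that a finitely generated structure in a finite language that is bi-interpretable, with parameters, with the ring $\mathbb Z$ is determined among finitely generated structures by one first-order sentence. ∎

**Proof of Corollary E.** Define $Z_I$ by equations of the form (5), with unknowns in $K$ and free unknown $x_0$. After adding unknowns, we may assume that every equation has one of the forms
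$$xx'=x'',\qquad x'=x^g\quad(g\in G),\qquad x=k\quad(k\in K).$$
Given $z\in K$, add the equation $x_0=z$. The resulting system is solvable exactly when $z\in Z_I$.

Let $M$ be the number of occurrences of unknowns in this system. Take one factor of $K^M$ for each occurrence, and define three subgroups.

* $H_1$ consists of the tuples that are constant on the occurrences of each unknown.
* $H_2$ is the product of the groups $\{(1,k,k):k\in K\}$, one for each equation of the first form.
* $H_3$ is the product of the groups $\{(k,1,k):k\in K\}$ for equations of the first form and $\{(k,k^g):k\in K\}$ for equations of the second form.

Here the coordinates belonging to an equation are listed in the order $x,x',x''$.

Let $h(z)\in K^M$ carry the right-hand sides of the equations of the third form, including $z$, in the corresponding coordinates, and $1$ elsewhere. The tuples that satisfy every equation separately form the set $h(z)H_3H_2$. The system is solvable exactly when this set meets $H_1$. Hence
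$$z\in Z_I\iff h(z)\in H_1H_2H_3 .$$

Embed $K^M$ in $G$ using $M$ distinct vertices of one level. The $H_i$ become finitely generated subgroups of $G$ that do not depend on $z$. In fact they are block subgroups in the sense of [GLN]. Since $h(z)$ is computable from $z$, membership in $H_1H_2H_3$ is undecidable. This product is a rational subset of $G$. ∎
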